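# On the area of the set of points of zero torsion for twist maps without invariant curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** For some $\alpha>0$ we construct exact twist maps of the annulus, arbitrarily $C^{1+\alpha}$-close to the integrable one, which have no essential invariant curve and whose cantori fill all but an arbitrarily small proportion of the area. Consequently, most points of a region of instability can have zero torsion, and the devil's staircase can be incomplete after the last invariant curve has disappeared.

## 1 Introduction

Let $\mathbb A=\mathbb T\times\mathbb R$, with $\mathbb T=\mathbb R/\mathbb Z$, and let $f$ be an exact symplectic twist map of $\mathbb A$. The basic example is the shear $f_0(x,y)=(x+y,y)$. The *torsion* of a point, introduced by Ruelle [Rue85], is the mean angular speed of tangent vectors along its orbit. It vanishes on the action-minimizing orbits. These include the orbits on essential invariant curves and those on the *cantori*, the Aubry–Mather Cantor sets which replace the broken curves.

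Florio [Flo20] proved that the set of points of zero torsion meets every $C^1$ essential curve, so its Hausdorff dimension is at least 1. In the other direction, Florio and Le Calvez [FLC20] proved that every bounded region of instability contains a set of positive area with non-zero torsion. How large can the set of zero torsion be when no invariant curve is left?

Earlier results suggest that at least its minimizing part should be small. A uniformly hyperbolic cantorus has dimension zero (MacKay [Mac87]), and so has the union of all such cantori (Fathi [Fat89]). Sinai asked for the dimension of the union of all cantori, hyperbolic or not; see [Fat89] and the recent discussion in [J26]. MacKay, Meiss and Percival [MMP87] gave numerical evidence that, without invariant curves, the resonance zones take up all the area, leaving none for the cantori.

The same issue arises for Aubry's devil's staircase $\varrho_f$, which gives the rotation number as a function of the cohomology class [Aub83]. The staircase is called *complete* if $\varrho_f'=0$ almost everywhere. Shi and Xue [SX26] proved Aubry's conjecture that it is complete when the minimizing orbits are uniformly hyperbolic. They also proved that it is incomplete when there are KAM curves for a set of rotation numbers of positive measure. Neither result covers non-hyperbolic maps without invariant curves.

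Our main result is the following.

**Theorem 1.1.** *There exists $\alpha>0$ with the following property. For every $\varepsilon>0$ there are an exact twist map $f$ with $\|f-f_0\|_{C^{1+\alpha}}<\varepsilon$ and a Borel set $\mathcal C$ of irrational numbers such that:*

1. *$f$ has no essential invariant curve;*
2. *for every $i\in\mathbb Z$, the cantori of $f$ cover a subset of $\mathbb T\times[i,i+1]$ of area greater than $1-\varepsilon$;*
3. *for every $i\in\mathbb Z$, the set $\mathcal C\cap[i,i+1]$ has measure greater than $1-\varepsilon$, and $\varrho_f(c)=c$ for all $c\in\mathcal C$.*

In particular, the dimension in Sinai's question can be 2. For $\varepsilon<1$ we also obtain two corollaries.

**Corollary 1.1.** *For this map the whole annulus is a region of instability, and the points of zero torsion occupy an area greater than $1-\varepsilon$ in each band $\mathbb T\times[i,i+1]$.*

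**Corollary 1.2.** *Its devil's staircase is incomplete. Thus, in class $C^{1+\alpha}$, the hyperbolicity in Aubry's completeness conjecture cannot be replaced by the absence of invariant curves.*

To our knowledge, no twist map with Hölder derivative was known whose cantori fill positive area. The exponent $\alpha$ is a small absolute constant which we do not compute. We do not settle the corresponding questions for $C^2$ maps or for the standard map.

The Hölder condition dictates the method. The iterates of a gap have summable lengths, so something must close them. A direct conjugation of the shear does this by varying the twist coefficient on very small scales, which a Hölder bound forbids. The gaps must instead be closed by a force that is almost independent of the momentum. The same force must work for a set of rotation numbers of positive measure, and must leave no lasting effect on the other orbits.

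We obtain this force from a fan of narrow potential wells issuing from one point of space-time. In the variables $(x/t,1/t)$ the fan is a pendulum, which we switch off slowly. Adiabatic invariance then makes the orbits go round an obstacle and return to their original straight lines, except for those in a much thinner band. A finer fan treats that band, and so on. Finally, we prove minimality by comparing our Hamiltonian with larger, non-convex ones which have invariant tori.

Several tools are classical: the lens transformation $(x,t)\mapsto(x/t,1/t)$, adiabatic invariants, and successive conjugations in the spirit of Anosov and Katok [AK70]. Bounding Mather's function by a graph selector is an idea of Paternain, Polterovich and Siburg [PPS03]. The last perturbation follows Herman's way of destroying all invariant curves [Her83].

Section 2 collects definitions and known facts. In Section 3 we deduce the results from Propositions 3.1 and 3.2. The first of these is proved in Subsections 3.1 to 3.4, beginning with a model pendulum.

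## 2 Notation, main definitions and first properties of minimizing orbits

For $x\in\mathbb R$ let $\|x\|=\operatorname{dist}(x,\mathbb Z)$. The letter $C$ denotes absolute constants which may change from line to line.

An *exact twist map* is a $C^1$ diffeomorphism of $\mathbb A$ with a lift $(x,y)\mapsto(x',y')$ given by
$$y=-\partial_1h(x,x'),\qquad y'=\partial_2h(x,x').$$
Here $h$ is $C^2$, $h(x+1,x'+1)=h(x,x')$, and $\partial_1\partial_2h$ is bounded above by a negative constant.

**Definition 2.1.** A sequence $(x_n)_{n\in\mathbb Z}$ is *minimizing* if each finite segment minimizes $\sum h(x_n,x_{n+1})$ among segments with the same endpoints.

**Fact 2.1** (see [Ban88], [MF94]).

1. A minimizing sequence is the projection of an orbit and has a rotation number. The recurrent minimizing orbits of a given irrational rotation number form either an essential invariant curve or a Cantor set, called a cantorus.
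2. Every essential invariant curve is a graph over $\mathbb T$, and its orbits are minimizing.
3. Let $\mathfrak a(c)$ be the infimum of the numbers $a$ such that the sums $\sum\big(h(x_n,x_{n+1})-c(x_{n+1}-x_n)+a\big)$ are bounded below over all finite sequences. This is Mather's function. It is convex and $C^1$.

The devil's staircase is $\varrho_f=\mathfrak a'$.

**Definition 2.2.** A sequence is *$c$-calibrated* if there are $a\in\mathbb R$ and a bounded 1-periodic function $\phi$ such that
$$\phi(x')-\phi(x)\le h(x,x')-c(x'-x)+a$$
for all $x,x'$, with equality for all pairs $(x_n,x_{n+1})$.

**Property 2.1.** A $c$-calibrated sequence is minimizing, and its rotation number $\rho$ equals $\varrho_f(c)$. Indeed, summing the inequality gives minimality and $\mathfrak a(c)\le a$. Testing on the sequence itself gives $\mathfrak a(c')\ge a+\rho(c'-c)$ for all $c'$.

**Definition 2.3.** Let $n\operatorname{Torsion}_n(f,z)$ be the angle, in turns, swept by the vertical vector $(0,1)$ at $z$ under an isotopy from the identity to $f^n$. The torsion at $z$ is $\lim_n\operatorname{Torsion}_n(f,z)$, when the limit exists.

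**Property 2.2.** Minimizing orbits have zero torsion. They have no conjugate points, so $Df^n(z)(0,1)$ points to the right for all $n\ge1$. By the twist condition, a lifted angle in $(-\frac12,0]$ is sent into $(-1,0)$. Induction gives $n\operatorname{Torsion}_n(f,z)\in(-\frac12,0)$.

We also use the existence of graph selectors.

**Fact 2.2** ([AOS18, Theorem 1.2]). If $\Lambda\subset T^*\mathbb T^2$ is a closed, smooth, embedded, exact Lagrangian submanifold, there is a Lipschitz function $\phi:\mathbb T^2\to\mathbb R$ with $(q,d\phi(q))\in\Lambda$ for almost every $q$.

## 3 Cantori of large total area

Theorem 1.1 follows from two propositions.

**Proposition 3.1.** *There is $\alpha\in(0,\frac1{100})$ with the following property. For every small $w>0$, putting $N=w^{-10\alpha}$, there are an exact twist map $g$ and a Borel set $\mathcal C$ of irrational numbers such that*
$$\|g-f_0\|_{C^1}\le \frac CN,\qquad \|g-f_0\|_{C^{1+\alpha}}\le \frac C{\sqrt N},\qquad |\mathcal C\cap[i,i+1]|\ge1-\frac CN\quad(i\in\mathbb Z).$$
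*Call an orbit of $g$ good if it avoids the strip $\|x\|\le w$ and, for some $c\in\mathcal C$, is $c$-calibrated with rotation number $c$. Then every $c\in\mathcal C$ is the rotation number of a good orbit. Moreover, each band $\mathbb T\times[i,i+1]$ contains an invariant set of area at least $1-C/N$ made of good orbits.*

The proof occupies Subsections 3.1 to 3.4.

**Proposition 3.2.** *Let $\omega>0$ be small and $0<w<\frac12$. Let $g$ be an exact twist map with generating function $h$ and $\|g-f_0\|_{C^1}\le\omega^3$. There is a smooth periodic function $B\ge0$, supported in $\|x\|<w$, with*
$$\|B\|_{C^2}\le C\omega,\qquad \|B\|_{C^3}\le \frac C{\omega w},$$
*such that the map generated by $h(x,x')+B(x)$ has no essential invariant curve.*

*Proof.* Fix $B_0\ge0$ supported in $[-\frac12,\frac12]$, smooth away from $0$, and equal to $\frac14-|x|$ near $0$. Fix a non-negative mollifier $\theta$ supported in $[-\frac12,\frac12]$ with $\theta(0)\ge1$, and put $\theta_r=r^{-1}\theta(\cdot/r)$. Let $B$ be the periodization of
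$$\omega^3w^2\,(B_0*\theta_{\omega^2})(x/w).$$
It has the stated bounds. Moreover $B''\le C\omega^3$ everywhere and $B''(0)\le-2\omega$.

The second derivatives of $h$ differ from those of $\frac12(x'-x)^2$ by $O(\omega^3)$. Along an orbit with $x_0=0$, the second variation of the new action is therefore at most
$$\sum(\xi_{n+1}-\xi_n)^2+C\omega^3\sum\xi_n^2-2\omega\xi_0^2 .$$
For $\xi_n=\max(1-|n|/M,0)$ with $M=\lceil2/\omega\rceil$, this is at most $-\omega+C\omega^2<0$. So no minimizing orbit meets $x=0$, and Fact 2.1(2) concludes. ∎

*Proof of Theorem 1.1.* Take $g$ from Proposition 3.1 and apply Proposition 3.2 with $\omega=(C/N)^{1/3}$. The resulting map is $f(x,y)=g(x,y+B'(x))$. By interpolation,
$$\|B\|_{C^{2+\alpha}}\le C\omega^{1-2\alpha}w^{-\alpha}\le CN^{-(1-2\alpha)/3+1/10}.$$
Hence $f\to f_0$ in $C^{1+\alpha}$ as $w\to0$, and (1) holds.

Since $B\ge0$ and $B$ vanishes near the good orbits, these remain calibrated orbits of $f$. Property 2.1 gives (3). Almost every point of the invariant sets in Proposition 3.1 is recurrent. By Fact 2.1(1) and the absence of invariant curves, such a point lies on a cantorus. This gives (2). ∎

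Corollary 1.1 now follows from Property 2.2. For Corollary 1.2, note that the monotone function $\varrho_f$ has derivative 1 at almost every point of $\mathcal C$.

### 3.1 A first model: a slowly vanishing pendulum

In this subsection $X$ is a position, $J$ a momentum and $u\ge0$ the time.

**Proposition 3.3.** *There is an absolute constant $\kappa\ge100$ with the following property. Let $N$ be large, $K=N^\kappa$ and $A=K^{5/4}$. There exist:*

- *smooth functions $W\le\widetilde W$ of $(X,J,u)$, 1-periodic in $X$, vanishing outside $\{|J|<N^2,\ \frac12N^{-3}<u<4A\}$;*
- *an odd smooth diffeomorphism $b$ of $\mathbb R$, with $b(z)=z$ for $|z|\ge N^2$;*
- *an even smooth function $\Theta$, vanishing outside $(-N^2,N^2)$;*

*such that the following hold.*

*(a) We have $|W_{JJ}|\le1/N$, $b'\ge\frac12$ and $b(1/K)>1$. The derivatives of order at most 3 of $\Theta$, of $b-\mathrm{id}$, and of $W$ with respect to $(X,J)$ are bounded by $K^C$.*

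*(b) $W=\widetilde W=0$ when $u\le A/4$ and $\|X\|\ge1/N$.*

*(c) Let $\|c\|>2/N$, and let $(X,J)(u)$ be the orbit of $\frac12J^2+\widetilde W$ starting at $(c,z)$. Then $|X-uJ-c|\le AN^3$ for all $u$. For $u\ge4A$,*
$$J=b(z),\qquad X-uJ=Y(c,z)+\Theta'(b(z)),$$
*where $Y$ is even in $z$. If $|z|\ge1/K$, then $W=\widetilde W$ along this orbit.*

*Proof.* Constants in the bounds $N^C$ below do not depend on $\kappa$, and only finitely many derivatives are used. Put $\eta=K^{-1/8}$. We choose $\kappa$ so large that every quantity $N^C\eta$ that occurs is at most $N^{-2}$.

**Step 1: the pendulum.** Fix smooth functions as follows:

- $\psi_0\ge0$ is even, supported in $(-1,1)$, with integral 1;
- $\chi$ is even, supported in $(-1,1)$, equal to 1 on $[-\frac12,\frac12]$, and non-increasing on $\mathbb R_+$;
- $\sigma$ takes values in $[0,1]$, equals 0 on $(-\infty,1]$, and equals 1 on $[2,\infty)$.

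Set
$$\psi(X)=\sum_{n\in\mathbb Z}N\psi_0(N(X-n)),\qquad \lambda(u)=1-\sigma(u/A)^8,$$
$$G_0(X,J,u)=\tfrac12J^2-\tfrac12\lambda(u)^2\psi(X)^2\chi(J/N^2).$$
Put $\mu(u)=K^{-1}+1-\lambda(u)$ and $U=K^{9/8}$. Since $\mu^{1/8}\ge\max(\sigma(u/A),K^{-1/8})$, we have for $j\ge1$
$$|\lambda^{(j)}|\le CA^{-j}\mu^{1-j/8}\le C\mu U^{-j}.\tag{1}$$

For $J\ge0$ we have $\partial_JG_0\ge J$. So for $E>0$ the equation $G_0=E$ has a unique positive solution $J=\mathcal J(X,u,E)$, which is even in $X$. With $v=\sqrt{2E}$, we have $\mathcal J\ge v$ and $0<\mathcal J_E\le1/v$. Also $\mathcal J=v$ if $\psi(X)=0$ or $v\ge N^2$.

In the region $v\ge\mu/100$,
$$|\partial_E^i\partial_u^j\mathcal J|\le N^Cv^{1-2i}U^{-j}\quad(i+j\ge1),\qquad |\partial_E\log\mathcal J_E|\le N^Cv^{-2}.\tag{2}$$
Indeed, for $v\le N^2/4$ we have $\mathcal J=(v^2+\lambda^2\psi^2)^{1/2}$. Its derivatives of order $n\ge1$ in $(v,\lambda\psi)$ are $O(v^{1-n})$, so (2) follows from (1) and $\mathcal J_E=1/\mathcal J$. For $N^2/4\le v\le N^2$ we differentiate implicitly, using $\partial_JG_0\ge1$. For $v\ge N^2$ the bounds are immediate.

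The action $\mathcal I(u,E)=\int_0^1\mathcal J\,dX$ tends to $\lambda(u)$ as $E\to0$, and $1/(2v)\le\mathcal I_E\le1/v$. For $I>\lambda(u)$ define $E_0(u,I)$ by $\mathcal I(u,E_0)=I$. From now on $v$ stands for $\sqrt{2E_0(u,I)}$. Then
$$1\le\partial_Iv\le2,\qquad v\ge I-\lambda(u).\tag{3}$$

On the set $v\ge\mu/50$, write $F=\mathcal O(M)$ if
$$|\partial_I^i\partial_u^jF|\le N^CMv^{-i}U^{-j}\qquad(i,j\ge0).$$
Implicit differentiation and (2) give $E_0=\mathcal O(v^2)$. On this set $1/(vU)\le50\eta$.

**Step 2: crossing one period.** We solve the Hamilton–Jacobi equation of $G_0$ for $|X|\le1$, with $X$ as evolution variable and energy $E_0(u,I)$ on $X=0$. The characteristics satisfy
$$\frac{du}{dX}=\mathcal J_E,\qquad\frac{dE}{dX}=-\mathcal J_u .$$
Near a point $(u_*,I_*)$ where $v=v_*$, use the variables $(u-u_*)/U$, $E/v_*^2$ and $(I-I_*)/v_*$. On a box of size $N^{-C}$, (2) shows that this vector field and its derivatives are bounded by $N^C/(v_*U)\le N^C\eta$.

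For $|X|\le1$ its flow is therefore $N^C\eta$-close to the identity, together with its derivatives. It sends the graph of $E_0(\cdot,I)$ to the graph of a smooth function $E_1(X,\cdot,I)$. Put $J_1=\mathcal J(X,u,E_1)$. For fixed $I$ the form $J_1dX-E_1du$ is closed, and
$$E_1-E_0=\mathcal O(\eta v^2),\qquad J_1-\mathcal J(X,u,E_0)=\mathcal O(\eta v).\tag{4}$$

The time $u$ changes by at most $2/v\le100K$ along a characteristic. Hence $E_1=E_0$ for $u\le A/2$ and for $u\ge3A$. The same holds for $I\ge N^2$.

**Step 3: a correction between the wells.** For $0\le X\le1$, the defect of periodicity is
$$D(X,u,I)=I-\int_{X-1}^XJ_1\,dX'=\mathcal O(\eta v).$$
Let $\theta(X)=\sigma(3X)$ and put
$$J_2=J_1+(\theta D)_X,\qquad E_2=E_1-\theta D_u .$$
For $X\le\frac13$ this pair equals $(J_1,E_1)(X)$. For $X\ge\frac23$ it equals $(J_1,E_1)(X-1)$. It therefore extends smoothly and periodically in $X$. The form $J_2dX-E_2du$ is closed, and $\int_0^1J_2\,dX=I$.

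The error $e=E_2-G_0(X,J_2,u)$ is supported in the strip $\frac13\le X\le\frac23$, modulo 1. There $\psi=0$, so $\partial_XJ_1=-\partial_uJ_1/J_1$. Since $D_X=J_1(X-1)-J_1(X)$, the $X$-derivatives of $D$ and $J_2$ are $\mathcal O(\eta v)$ on this strip. It follows that
$$e=-\theta D_u-J_1(\theta D)_X-\tfrac12\big((\theta D)_X\big)^2=\mathcal O(\eta v^2),$$
with the same bound for its $X$-derivatives.

On the strip $J_2=v+\mathcal O(\eta v)$. By (3) we can solve $J=J_2(X,u,I)$ for $I$ whenever $J\ge\mu/40$. Define
$$q(X,J,u)=\sigma(16J/\mu)\,e\big(X,u,I(X,J,u)\big),$$
extended by zero and periodically. Then $|\partial_X^i\partial_J^jq|\le N^C\eta v^{2-j}$. Also $q=0$ for $J\ge N^2$ and for $u\notin(A/2,3A)$. Set
$$G=G_0+q(X,J,u)+q(-X,-J,u).$$
Then $|G_{JJ}-1|\le CN^{-2}$, so $G$ is convex in $J$. It is invariant under $(X,J)\mapsto(-X,-J)$.

For $m\ge1/(2K)$ put $I(m)=\mathcal I(0,m^2/2)$. We have
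$$\tfrac12\le I'(m)\le1,\qquad I(m)\ge\max(m,1+m/2).$$
By (3), $v(u,I(m))\ge\mu(u)/4$ for all $u$, so the cutoff in $q$ equals 1 on the corresponding solution. Thus
$$S(X,u,m)=\int_0^XJ_2(X',u,I(m))\,dX'-\int_0^uE_0(u',I(m))\,du'$$
solves $S_u+G(X,S_X,u)=0$ exactly, and so does $S(-X,u,m)$.

We have $S_X>0$. By (2) and (4),
$$S_{Xm}=I'(m)\,\mathcal J_E(X,u,E_0)\,\partial_IE_0\,\big(1+O(N^{-2})\big).$$
In particular, $S_{Xm}(X)$ and $S_{Xm}(-X)$ are positive and their ratio lies in $[\frac12,2]$.

**Step 4: the comparison Hamiltonian.** By rescaling a fixed function, choose $m(z)$ smooth, even and convex, equal to $|z|$ for $|z|\ge1/K$ and constant for $|z|\le1/(2K)$. Put
$$s(z)=z/m(z),\qquad b(z)=s(z)I(m(z)).$$
Then $|s|\le1$, $s'\ge0$, $sm'\ge0$ and $s'm+sm'=1$. Where $m'\ne0$ we have $|s|\ge\frac12$. Moreover $b'=s'I+sm'I'\ge\frac12$ and $b(1/K)>1$.

Choose smooth $\xi,\zeta$ vanishing at $0$, with derivatives in $[0,1]$, such that:

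- $\xi'=1$ for $u\le A/4$, and $\xi'=0$ for $u\ge A/2$;
- $\zeta'=0$ for $u\le3A$, and $\zeta'=1$ for $u\ge4A$.

With $m,s,b$ evaluated at $z$ and $I=I(m)$, define
$$\Sigma(X,u,z)=\frac{1+s}2S(X,u,m)+\frac{1-s}2S(-X,u,m)+\xi(u)\frac{m^2-z^2}2+\zeta(u)\frac{I^2-b^2}2 .$$
Then $\Sigma(X+1,u,z)=\Sigma(X,u,z)+b(z)$, and
$$\Sigma_{Xz}=\frac{s'}2\big(S_X(X)+S_X(-X)\big)+\frac{m'}2\big((1+s)S_{Xm}(X)-(1-s)S_{Xm}(-X)\big).$$
The second term is positive where $m'\neq0$, because $|s|\ge\frac12$ there. The first is non-negative, and positive where $m'=0$. So $\Sigma_{Xz}>0$.

Since $\Sigma_X=z$ for $|z|\ge N^2$, the formula
$$\widetilde G(X,\Sigma_X,u)=-\Sigma_u$$
defines a smooth Hamiltonian. It equals $G$ where $|z|\ge1/K$. We check that $\widetilde G\ge G$ for $|z|<1/K$.

- For $u\le A/2$ we have $\Sigma_X=s\sqrt{m^2+\psi^2}$. Hence $G(X,\Sigma_X,u)\le z^2/2\le-\Sigma_u$.
- For $A/2\le u\le3A$, up to a function of $z$, $\Sigma$ is a convex combination of two solutions. We use the convexity of $G$.
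- For $u\ge3A$ we have $\Sigma_X=b$. Hence $G(X,\Sigma_X,u)=b^2/2\le-\Sigma_u$.

If $u\le A/4$ and $\psi(X)=0$, then $\Sigma_X=z$ and $-\Sigma_u=z^2/2$, so $\widetilde G=G=\frac12J^2$. For $u\ge4A$,
$$\Sigma=bX-\tfrac12b^2u-\Theta(b),$$
which defines an even function $\Theta$ vanishing for $|b|\ge N^2$. Set
$$W=\sigma(2N^3u)\big(G-\tfrac12J^2\big),\qquad\widetilde W=\sigma(2N^3u)\big(\widetilde G-\tfrac12J^2\big).$$
The support conditions and (b) hold. So does (a), because all the scales above lie between $K^{-C}$ and $K^C$.

**Step 5: the orbits.** For $|z|\ge N^2$ the motion is free. Let $|z|\le N^2$ and $\|c\|>2/N$. Until time $N^{-3}$ the orbit stays where $\psi=0$, so the last cutoff does not affect it. It is thus an orbit of $\widetilde G$.

By Jacobi's theorem, $z$ and $\Sigma_z$ are constant along this orbit. Put $Y(c,z)=\Sigma_z(c,0,z)/b'(z)$. This is even in $z$, because $\Sigma(c,0,z)$ is odd. The formula for $\Sigma$ when $u\ge4A$ gives the final state in (c). The constancy of $z$ gives the last assertion of (c).

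Finally, $X\mapsto\Sigma_z(X,u,z)/b'(z)$ is increasing and commutes with translation by 1. For $u\le4A$, its value at $X=0$ is $O(AN^2)$ by (3). Hence $|X(u)-c|\le CAN^2$. Since $|J|\le N^2$, and $X-uJ$ is constant after time $4A$, the bound in (c) follows. ∎

### 3.2 One generation of wells

Fix a small absolute constant $\delta\le\frac1{100}$ and put $\alpha=\delta/(10\kappa)$. Starting from a small $w_0$, define
$$K_k=w_k^{-\delta},\qquad w_{k+1}=w_k/K_k,\qquad N_k=K_k^{1/\kappa}=w_k^{-10\alpha},\qquad A_k=K_k^{5/4}.$$
Omitting the index $k$ when it is clear, put
$$\tau=w^{-1/2},\quad\nu=w^{3/2},\quad\Delta=\nu K^{4/3},\quad R=wN^2,\quad r=w^{2/3},$$
$$t_k=\frac{\tau}{8A},\qquad T=4\tau N^3,\qquad L=w^{-2/5}.$$
We choose $\delta$ so that every power $K^C$ that occurs is at most $w^{-1/100}$. For $w_0$ small, $\sum_k1/N_k\le2/N_0$ and
$$2L\le t_k,\qquad 6R<r,\qquad 4NT\Delta\le r,\qquad N^2Tr\le1,\qquad \nu AN^3<\Delta/N,\tag{5}$$
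$$t_{k+1}\ge128\,t_k,\qquad\frac{2R_{k+1}}{t_{k+1}}\le\Delta_{k+1}\le\nu_kK_k^{-1/8}\le\frac{\nu_k}{N_{k+1}} .\tag{6}$$
For (6), note that $\Delta_{k+1}/\nu_k=K_k^{-1/6+4\delta/3}$.

**Windows.** Let $\mathcal U_{-1}=\mathbb R$. A *window of level $k$* is an interval $[i\Delta,(i+1)\Delta]\subset\mathcal U_{k-1}$ on which
$$\|ny\|\ge r\qquad\text{for all }0<|n|\le NT.\tag{7}$$
Let $\mathcal U_k$ be the open set of points $y$ of these windows which are at distance more than $2\Delta/N$ from the endpoints and satisfy $\|y/\nu\|>2/N$.

In a unit interval, $\mathcal U_{k-1}\setminus\mathcal U_k$ has measure at most $C/N_k$. Indeed, for $k\geq1$ the set $\mathcal U_{k-1}$ has $O(1/\nu_{k-1})$ boundary points there, each costing $O(\Delta_k)$. Condition (7) costs $O(NTr)$, and the last two restrictions cost $O(1/N)$.

Thus $\mathcal C=\bigcap_k\mathcal U_k$ consists of irrational numbers and has measure at least $1-C/N_0$ in each unit interval.

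**Zones.** We work in $\mathbb R^3\ni(x,y,t)$, where $\mathbb Z^2$ translates $(x,t)$. For $p=(l,n)\in\mathbb Z^2$ put
$$d_p=x-l-(t-n)y,\qquad d=d_{(0,0)} .$$
The *zone* $Z_k^p$ is the set where $y$ lies in a window of level $k$, $|d_p|\le R_k$ and $|t-n|\le T_k$. By (5) and (7), the zones of a given level are pairwise disjoint.

A function $Q(y,d,t)$ is regarded as a function of $(x,y,t)$, and $[Q]$ denotes the sum of its $\mathbb Z^2$-translates. The equations of $\frac12y^2+Q$ read $\dot d=Q_y$, $\dot y=-Q_d$.

**Avoiding the earlier generations.** Fix a window of level $k$ with centre $c_0$. Let $\mathcal B$ be the union of the intervals $[n-T_j,n+T_j]$ over all $j<k$ and $0<|n|\le2T_k$ with $\|nc_0\|\le3R_j$.

**Lemma 3.1.** *There is a smooth odd function $\vartheta$ with $0\le\vartheta'\le3$, $|\vartheta(t)-t|\le L_k$, and $\vartheta'=0$ near $\mathcal B$. Moreover, a point of $Z_k^0$ with $y$ in this window and $t\notin\mathcal B$ lies in no $Z_j^p$ with $j<k$ and $p\ne0$.*

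*Proof.* By (7), only levels with $3R_j\ge r_k$ contribute to $\mathcal B$. For these $w_j\ge w_k^{3/4}$, so $N_jT_j\le L_k$.

Two integers contributing at level $j$ differ by more than $N_jT_j$, by (7) at that level and $6R_j<r_j$. Hence $\mathcal B$ occupies a proportion at most $\sum_j6/N_j<\frac12$ of any interval of length $L_k$. We can therefore choose $\vartheta$ as required, with $\vartheta(iL_k)=iL_k$ for all $i\in\mathbb Z$.

Suppose the point lies in $Z_j^{(l,n)}$. If $n=0$, then $l=0$. Otherwise $|n|\le2T_k$ and $r_k\le\|ny\|\le2R_j$. Then $\|nc_0\|\le2R_j+2T_k\Delta_k\le3R_j$, so $t\in\mathcal B$. ∎

**The perturbation.** Take $W,\widetilde W,b,\Theta$ from Proposition 3.3 with $N=N_k$, and put
$$b_k(d)=w\,b(d/w),\qquad\Theta_k(d)=\nu w\,\Theta(d/w).$$
By (a),
$$|d|\ge w_{k+1}\ \Longrightarrow\ |b_k(d)|>w_k.\tag{8}$$

In each window choose a cutoff $0\le\chi_*\le1$ supported in its interior, equal to 1 at distance at least $\Delta/N$ from its endpoints, with $|\chi_*^{(i)}|\le C(N/\Delta)^i$. For $y$ in that window, $t>0$ and $s=\vartheta(t)$, define
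$$Q_k(y,d,t)=\chi_*(y)\,\vartheta'(t)\,\frac{w^2}{s^2}\,W(X,J,u),\qquad X=\frac{y+d/s}{\nu},\quad J=\frac dw,\quad u=\frac\tau s.\tag{9}$$
Set $Q_k=0$ if $s=0$ or if $y$ lies in no window. Extend it to negative times by
$$Q_k(y,d,-t)=Q_k(y,-d,t).$$
Define $\widetilde Q_k$ in the same way from $\widetilde W$. Both functions are smooth and supported in $Z_k^0\cap\{|t|\ge t_k\}$, and $Q_k\le\widetilde Q_k$.

Finally, fix a smooth $\beta$ supported in $(-\frac14,\frac14)$ with integral 1, and put
$$\Gamma_k=\widetilde Q_k-2\beta(t)\Theta_k(d).$$
For a Hamiltonian $H$, write $\Omega_H=y\,dx-H\,dt$. Let $\Omega_0$ be this form for $H=\frac12y^2$.

**Lemma 3.2.** *There is a smooth embedding $\Psi_k$ of $\{y\in\mathcal U_k\}$ into $\mathbb R^3$ which commutes with $\mathbb Z^2$, preserves $t$, keeps $y$ in the same window, and has the following properties.*

1. *$\Psi_k^*\Omega_{y^2/2+[\Gamma_k]}=\Omega_0+dF_k$, with $F_k$ periodic.*
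2. *Outside the zones of level $k$, $\Psi_k=\mathrm{id}$ and $F_k=0$. Points of a zone are mapped into that zone.*
3. *On $Z_k^p\cap\{|t-n|\le t_k\}$, where $p=(l,n)$, we have $d_p\circ\Psi_k=b_k(d_p)$.*
4. *If $P\in Z_k^p$ and $|d_p(P)|\ge w_{k+1}$, then $[Q_k]=[\widetilde Q_k]$ at $\Psi_k(P)$.*
5. *If $P\in Z_k^p$, $|d_p(P)|\le R_{k+1}$ and $|t-n|\ge t_{k+1}$, then $\Psi_k(P)=P$ and $[Q_k](P)=[\widetilde Q_k](P)=0$.*

*In (3) to (5), the points are taken in the domain of $\Psi_k$.*

*Proof.* Consider first the Hamiltonian $\frac12y^2+\Gamma_k$, without its translates. We have $\nu\tau=w$. Where $\chi_*=1$, the substitution (9) therefore turns the equations of $\widetilde Q_k$ into
$$\frac{dX}{du}=J+\widetilde W_J,\qquad\frac{dJ}{du}=-\widetilde W_X,\qquad\text{with}\quad y=\nu(X-uJ).$$

Let $c\in\mathcal U_k$. Follow backwards the orbit with $(y,d)=(c,z)$ for $t\ge T$. By Proposition 3.3(c) and (5), it stays where $\chi_*=1$. For $\frac14\le t\le t_k$ it satisfies
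$$d=b_k(z),\qquad y=\nu Y(c/\nu,z/w)+\Theta_k'(d).$$

Now follow forwards the orbit with $(y,d)=(c,z)$ for $t\le-T$. We use the symmetry $(d,t)\mapsto(-d,-t)$ and the parities of $b$, $Y$ and $\Theta$. For $-t_k\le t\le-\frac14$ this orbit satisfies
$$d=b_k(z),\qquad y=\nu Y(c/\nu,z/w)-\Theta_k'(d).$$
The term $-2\beta\Theta_k$ preserves $d$ and adds $2\Theta_k'(d)$ to $y$. So the two pieces belong to one orbit, which leaves along the line on which it arrived. We take $\beta\ge0$, so that its slope stays in the window throughout.

Map the point at time $t$ of that line to the point at time $t$ of this orbit. Lines with $|d|\ge R$ are orbits. Hence this map sends points of $Z_k^0$ into $Z_k^0$ and is the identity elsewhere.

The map conjugates two Hamiltonian flows and is the identity for $t\le-T$. So the pull-back of $\Omega_{y^2/2+\Gamma_k}$ differs from $\Omega_0$ by a closed form, which vanishes outside $Z_k^0$. Each component of the domain is convex, and the complement of $Z_k^0$ in it is connected. The form thus has a primitive vanishing outside $Z_k^0$.

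Since the zones are disjoint, periodic extension gives $\Psi_k$ and (1) to (3). Property (4) is the last assertion of Proposition 3.3(c).

For (5), take $p=0$ and $t\ge t_{k+1}$. By (6), at this time and at all later times the line $(y,d)$ has
$$u\le\frac{2\tau}{t_{k+1}}\le\frac A8,\qquad\|X\|>\frac2N-\frac{2R_{k+1}}{\nu\, t_{k+1}}\ge\frac1N .$$
By Proposition 3.3(b), both perturbations vanish near this half-line, which is therefore an orbit. Negative times are symmetric. ∎

### 3.3 Superposition of the generations

For $i\le k$ put
$$\Theta_{i,k}=\Theta_k\circ b_{k-1}^{-1}\circ\dots\circ b_i^{-1},\qquad\Theta_{k,k}=\Theta_k .$$
This function is supported in $[-R_i,R_i]$. Let $V_k=-2\beta(t)\Theta_{0,k}(d)$ and
$$H_k=\tfrac12y^2+\sum_{j\le k}[Q_j+V_j],\qquad\widetilde H_k=\tfrac12y^2+\sum_{j\le k}[\widetilde Q_j+V_j].$$
Then $H_k\le\widetilde H_k$. The map $\Phi_k=\Psi_0\circ\dots\circ\Psi_k$ is defined on $\{y\in\mathcal U_k\}$. Put $\Phi_{-1}=\mathrm{id}$.

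**Lemma 3.3.** *On $\{y\in\mathcal U_{k-1}\}$,*
$$[Q_k]\circ\Phi_{k-1}=[Q_k],\qquad[\widetilde Q_k]\circ\Phi_{k-1}=[\widetilde Q_k].\tag{10}$$
*On $\{y\in\mathcal U_k\}$,*
$$\Phi_k^*\Omega_{\widetilde H_k}=\Omega_0+d\mathcal F_k,\tag{11}$$
*where $\mathcal F_k$ is periodic and vanishes outside the zones of level at most $k$.*

*Proof.* Let $P$ belong to the support of $Q_k$ or $\widetilde Q_k$, and let $j<k$. By Lemma 3.1, the only zone of level $j$ that can contain $P$ is $Z_j^0$. By Lemma 3.2(2) and (5), $\Psi_j(P)=P$. Thus the injective map $\Phi_{k-1}$ fixes both supports and their translates pointwise. This gives (10).

For $i<k$ we have
$$[\beta\Theta_{i,k}]\circ\Psi_i=[\beta\Theta_{i+1,k}].$$
Indeed, both sides vanish outside the zones of level $i$, and inside a zone this is Lemma 3.2(3). Consequently
$$[\widetilde Q_k+V_k]\circ\Phi_{k-1}=[\Gamma_k].$$
Now (11) follows by induction from Lemma 3.2(1), with $\mathcal F_k=\mathcal F_{k-1}\circ\Psi_k+F_k$. ∎

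In the next lemma, norms are taken in $(x,y)$, uniformly in $t$.

**Lemma 3.4.** *We have $\|[Q_k+V_k]\|_{C^2}\le C/N_k$ and $\|[Q_k+V_k]\|_{C^3}\le w_k^{-2}$. Consequently $\|[Q_k+V_k]\|_{C^{2+\alpha}}\le CN_k^{-1/2}$.*

*Proof.* The translates of $Q_k$ have disjoint supports, and so do those of $V_k$. It suffices to estimate one copy of each.

In (9) we have $u\le4A$, $|t-s|\le L$ and $L/s\le K^Cw^{1/10}$. On the factor $W$, the derivatives act as
$$\partial_x=\frac1w(u\,\partial_X+\partial_J),\qquad\partial_y=\frac1w\big((s-t)u\,\partial_X-t\,\partial_J\big).$$
Consider the second derivatives in which $\chi_*$ is not differentiated. One term is $\chi_*\vartheta'(t/s)^2W_{JJ}=O(1/N)$. All the others are $O(K^CL/s)$.

For the terms containing a derivative of $\chi_*$, we use
$$\frac{w}{s\Delta}=\frac{u\nu}\Delta\le4K^{-1/12},\qquad|W|+|W_J|\le N^4 .$$
The second bound follows from $|W_{JJ}|\le1/N$ and the support of $W$. These terms are therefore $O(N^6K^{-1/12})=O(1/N)$. Derivatives of order 0 and 1 are $O(K^Cw)$. Those of order 3 are $O(K^CT/w)=O(K^Cw^{-3/2})$.

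For $V_k$, each $b_j^{-1}$ with $j<k$ has first derivative at most 2. Its derivative of order $i=2,3$ is at most $K_k^Cw_k^{1-i}$. The chain rule gives
$$|\Theta_{0,k}^{(i)}|\le C^kK_k^C\nu_kw_k^{1-i}\qquad(0\le i\le3).$$
As $C^k\le N_k$ for small $w_0$, this proves both bounds.

Finally, interpolation bounds the $C^{2+\alpha}$ norm by $CN_k^{-1+\alpha}w_k^{-2\alpha}=CN_k^{-4/5+\alpha}$. ∎

### 3.4 Passing to the limit: proof of Proposition 3.1

Take $w_0=w$. By Lemma 3.4, the Hamiltonians $H_k$ are uniformly convex in $y$. They converge to a Hamiltonian $H$, continuous in $t$, with
$$\|H-\tfrac12y^2\|_{C^2}\le C/N_0,\qquad\|H-\tfrac12y^2\|_{C^{2+\alpha}}\le CN_0^{-1/2}.$$
Its time-one map $g$ is an exact twist map with the required bounds. The generating function $h$ of $g$ is the integral of $\Omega_H$ along the orbit from $x$ to $x'$. It is the uniform limit of the corresponding functions $h_k$ of $H_k$.

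Fix $c\in\mathcal C$ and put
$$\ell(x,x')=h(x,x')-c(x'-x)+\tfrac12c^2.$$

**Step 1: a lower bound for the action.** Write $\Phi_k(x,c,t)=(\bar x,\bar y,t)$. The map
$$(x,t)\longmapsto\big(\bar x,\,t;\ \bar y-c,\ \tfrac12c^2-\widetilde H_k(\bar x,\bar y,t)\big)$$
embeds $\mathbb T^2$ in $T^*\mathbb T^2$. By (11), it pulls the Liouville form back to $d\big(\mathcal F_k+c(x-\bar x)\big)$. Its image is therefore an exact Lagrangian torus.

Fact 2.2 and the inequality $H_k\le\widetilde H_k$ give a Lipschitz function $\phi_k$ on $\mathbb T^2$ such that
$$\partial_t\phi_k+H_k(x,c+\partial_x\phi_k,t)\le\tfrac12c^2\quad\text{almost everywhere.}$$
Since $H_k$ is convex in $y$, mollification preserves this inequality up to an arbitrarily small error. Fenchel's inequality, integrated along an orbit, then yields
$$\phi_k(x',0)-\phi_k(x,0)\le h_k(x,x')-c(x'-x)+\tfrac12c^2 .$$

Taking $|x'-x|\le1$ bounds the oscillation of $\phi_k(\cdot,0)$ by a constant $M$ independent of $k$. Summing and letting $k\to\infty$, we obtain $\sum\ell(x_n,x_{n+1})\ge-M$ for every finite sequence.

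Let $\phi(x)$ be the infimum of these sums over the sequences ending at $x$, the empty sum included. This function is periodic and upper semicontinuous, takes values in $[-M,0]$, and satisfies
$$\phi(x')-\phi(x)\le\ell(x,x').\tag{12}$$

**Step 2: the limiting orbits.** The set of $x\in\mathbb T$ for which the line $(x+ct,c,t)$ meets a zone of level $k$ during $|t|\le t_*$ has measure at most $2R_k(2T_k+2t_*+1)$. This is summable in $k$.

By the Borel–Cantelli lemma, for almost every $x$ the line meets zones of only finitely many levels on each bounded time interval. For such $x$, the sequence $\Phi_k(x+ct,c,t)$ is eventually constant on each bounded interval. Call its limit $\gamma_x(t)$.

Fix such an interval and take $k$ so large that no zone of higher level is met. At time $t$ in the interval put
$$P_k=(x+ct,c,t),\qquad P_{j-1}=\Psi_j(P_j),$$
so that $P_{-1}=\gamma_x(t)$. The slope of $P_j$ lies in a window of level $j+1$. We claim that for $-1\le j\le k$ and $p=(l,n)$,
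$$|t-n|\le t_{j+1}\ \Longrightarrow\ |d_p(P_j)|>w_{j+1}.\tag{13}$$

If (13) fails, then $P_j\in Z_{j+1}^p$. For $j=k$ this is excluded. For $j<k$ we argue by downward induction. Lemma 3.2(2) and (3) give $P_{j+1}\in Z_{j+1}^p$ and $d_p(P_j)=b_{j+1}(d_p(P_{j+1}))$. By induction $|d_p(P_{j+1})|>w_{j+2}$, and (8) gives a contradiction.

By (13), whenever $P_j$ lies in a zone of level $j$, either (4) or (5) of Lemma 3.2 applies. In all cases $[\widetilde Q_j-Q_j](P_{j-1})=0$. By (10), $\widetilde H_k-H_k$ vanishes along $\gamma_x$. This function is non-negative, so its gradient vanishes there too.

By (11), $\gamma_x$ is an orbit of $\widetilde H_k$ on our interval. It is thus an orbit of $H_k$ for all large $k$, and hence of $H$. The case $j=-1$ of (13) shows that at integer times it avoids the strip $\|x\|\le w_0$.

**Step 3: calibration.** Let $\pi(x)$ be the first coordinate of $\gamma_x(0)$. By equivariance, the first coordinate of $\gamma_x(n)$ is $\pi(x+nc)$.

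Call $n\in\mathbb Z$ *free* if $(x+nc,c,n)$ lies in no zone. We have $\sum_k2R_k(2T_k+1)<1$, and the rotation by $c$ is ergodic. So for almost every $x$ the free times are unbounded in both directions.

At a free time $\pi(x+nc)=x+nc$ and every $\mathcal F_k$ vanishes. By (11) and Step 2, the action of $\gamma_x$ between two free times $n_1<n_2$ is $\frac12c^2(n_2-n_1)$. The sum of $\ell$ along this segment is therefore zero.

By (12), the periodic function
$$e(x)=\ell\big(\pi(x),\pi(x+c)\big)+\phi(\pi(x))-\phi(\pi(x+c))$$
is non-negative. We have just shown that $\sum_{n\in\mathbb Z}e(x+nc)\le M$ almost everywhere. Poincaré recurrence gives $e=0$ almost everywhere.

Thus, for almost every $x$, the orbit $\gamma_x$ is $c$-calibrated. Its values at free times show that its rotation number is $c$. It is a good orbit.

**Step 4: area.** Now let $c$ vary. The sets
$$\{(x,c)\in\mathbb T\times\mathcal C:\ (x,c,0)\text{ lies in no zone of level greater than }k\}$$
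increase to a set of full measure in $\mathbb T\times\mathcal C$. On the $k$-th set, the map $(x,c)\mapsto\gamma_x(0)$ coincides with $\Phi_k$ at time 0. The latter is injective, and it preserves area by (11).

Each orbit stays in its window of level 0, and by (7) this window contains no integer. So the good orbits with $c\in\mathcal C\cap[i,i+1]$ fill an invariant subset of $\mathbb T\times[i,i+1]$ of area at least $|\mathcal C\cap[i,i+1]|\ge1-C/N_0$. ∎
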